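\documentclass{elsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\def\abs#1{\vert#1\vert}
\def\norm#1{\Vert#1\Vert}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\Ur{{\mathbb U}}
\def\Ex{{\mathbb E}\,}
\def\F{{\mathcal F}}
\def\e{{\varepsilon}}
\def\Mol{{\mathrm{Mol}}}
\def\sgn{{\mathrm{sgn}\,}}
\def\diam{{\mathrm{diam}\,}}

\begin{document}
\begin{frontmatter}

\title{Uniform and coarse embeddings of the Urysohn metric space into Banach spaces of finite cotype}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $2\leq q<\infty$ we determine all pairs of moduli with which the universal Urysohn metric space $\Ur$ can be mapped into a Banach space of cotype $q$. In particular, $\Ur$ embeds uniformly into a space of cotype $q$ if and only if $q>2$, yet it embeds coarsely into a space of cotype $2$, which can be taken to be a separable dual. The best compression is $t^{1-2/q}$ for $q>2$ and $\log t$ for $q=2$. It follows that coarse embeddability of one Banach space into another does not imply uniform embeddability.
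\end{abstract}
\begin{keyword}
Urysohn metric space \sep coarse embedding \sep uniform embedding \sep cotype \sep Lipschitz-free space \sep separable dual

\MSC 46B85 \sep 46B07 \sep 46B80 \sep 51F30
\end{keyword}
\end{frontmatter}

\section{Introduction}

A theorem of Pestov \cite{pestov} asserts that no uniformly convex Banach space contains the universal Urysohn metric space $\Ur$, either uniformly or coarsely. The proof averages a hypothetical embedding over finite groups of isometries, which are supplied by the extension theorem of Hrushovski \cite{hrushovski}, Solecki \cite{solecki} and Vershik \cite{vershik}. Every separable metric space sits isometrically inside $\Ur$, and $\Ur$ is bi-Lipschitz equivalent to a subset of $c_0$ \cite{aharoni}. So the question behind the theorem is how good the geometry of a Banach space can be if it is to accommodate all separable metric spaces at once. We answer this question when the geometry is measured by cotype.

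Let $\rho_1,\rho_2\colon(0,\infty)\to[0,\infty)$ be non-decreasing. Say that a map $\phi$ from a metric space to a normed space has {\em moduli} $(\rho_1,\rho_2)$ if
\[\rho_1(d(x,y))\leq\norm{\phi(x)-\phi(y)}\leq\rho_2(d(x,y))\quad\mbox{whenever }x\neq y.\]
A {\em coarse embedding} is a map that has moduli with $\rho_1$ unbounded. A {\em uniform embedding} is an injection that is uniformly continuous together with its inverse. On a geodesic space, such as $\Ur$ or a convex set, this amounts to having moduli with $\rho_1>0$ and $\rho_2(0+)=0$.

A seminorm has {\em cotype} $q\in[2,\infty)$ with constant $C$ if for all vectors $v_1,\ldots,v_k$
\[\Big(\sum_i\norm{v_i}^q\Big)^{1/q}\leq C\Big(\Ex\Big\Vert\sum_i\e_iv_i\Big\Vert^q\Big)^{1/q},\]
where $\e_i$ are independent uniform random signs. The condition becomes stronger as $q$ decreases, and no non-zero space satisfies it with $q<2$. Uniformly convex spaces have finite cotype, while $c_0$ does not.

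Two larger classes of targets are known to be excluded. Kalton \cite{kalton07} proved that $c_0$ has no uniform or coarse embedding into a reflexive space, and Mendel and Naor \cite{MN} proved the same for spaces of non-trivial type. Lafforgue \cite{lafforgue} found expanders that embed coarsely into no space of the latter class. For a long time it was unknown whether finite cotype alone is an obstruction (see \cite{MN}, Question 1 in \cite{GMN}, and Question 8 in \cite{eskenazis}), and likewise whether being a separable dual is one \cite{BLPP}.

Both questions were recently answered. Cheng and Liu \cite{CL} showed that, for $0<\alpha<1$, the Lipschitz-free space over any snowflake $(M,d^\alpha)$ has cotype $q$ for all $q>2/(1-\alpha)$. Hence $\Ur$ embeds uniformly and coarsely into a space of any prescribed cotype $q>2$. Sari \cite{sari} constructed a coarse Lipschitz embedding of $c_0$ into a separable dual. These results do not address cotype $2$, nor the optimal moduli for a given cotype.

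In all of the above, uniform and coarse embeddings behave alike. Whether the two kinds of embeddability are equivalent for Banach spaces is a well-known problem (Problem 1.1 in \cite{braga}). They are equivalent when the target is a Hilbert space \cite{randri}, and a uniform embedding into $E$ always produces a coarse one into $\ell^p(E)$ \cite{rosendal}. On the other hand, Naor \cite{naor} showed that a Lipschitz map on a net need not be at a bounded distance from a uniformly continuous map.

In the present paper we find all possible moduli for every cotype (Theorem \ref{th:main}). A map from $\Ur$ to a Banach space of cotype $q$ with moduli $(c\rho_1,\rho_2)$, for some $c>0$, exists if and only if there is a constant $K$ such that for all $0<s\leq t$
\begin{align}
\rho_1(t)&\leq K\,(t/s)^{1-2/q}\rho_2(s) &&\mbox{in the case }q>2,\label{eq:q}\\
\rho_1(t)&\leq K\big(\rho_2(s)+\rho_2(0+)\log_2(t/s)\big) &&\mbox{in the case }q=2.\label{eq:2}
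\end{align}
When the condition holds, every metric space admits such a map, equivariant under its group of isometries.

Thus {\em $\Ur$ has no uniform embedding into a Banach space of cotype $2$}, whereas {\em every metric space has a coarse embedding into a Banach space of cotype $2$}. In particular, $c_0$ embeds coarsely but not uniformly into one and the same Banach space, which solves the problem mentioned above in the negative. The optimal compression of a coarse embedding of $\Ur$ is $t^{1-2/q}$ for $q>2$ and $\log t$ for $q=2$, and the free space over $(c_0,d^\alpha)$ has cotype $2/(1-\alpha)$ and no better. Finally, the optimal compression is attained in separable duals of the given cotype (Section \ref{s:dual}).

The necessity of (\ref{eq:q}) and (\ref{eq:2}) comes from Pestov's averaging, combined with a smoothing argument that is run through all scales. For $q>2$ our construction is a refinement of the one in \cite{CL}. For $q=2$ a different construction is needed, and it is based on approximation by trees.

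\section{The Urysohn space and molecules}

All vector spaces are real. The Urysohn space $\Ur$ is the complete separable metric space that is universal for separable metric spaces and in which every isometry between finite subsets extends to an isometry of the whole space. We will use the following stronger form of homogeneity.

\begin{theorem}[Solecki \cite{solecki}, Vershik \cite{vershik}]
\label{th:sv}
Every finite $A\subseteq\Ur$ lies in a finite $B\subseteq\Ur$ such that each isometry between two subsets of $A$ extends to an isometry of $B$ onto itself. \qed
\end{theorem}

A {\em molecule} on a set $M$ is a finitely supported function $v\colon M\to\R$ with sum zero. Molecules form a vector space $\Mol(M)$. We regard them as signed measures, and write $\delta_x$ for a point mass and
\[v(T)=\sum_{x\in T}v(x),\qquad\langle f,v\rangle=\sum_xf(x)v(x),\qquad\norm v_1=\sum_x\abs{v(x)}.\]

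Given a norm on $\Mol(M)$ and a base point $o$, the {\em canonical map} $x\mapsto\delta_x-\delta_o$ takes $M$ into the completion. If the norm is invariant under a group of permutations of $M$, then the formula $g\cdot v=g_\ast v+\delta_{go}-\delta_o$ defines an action of this group by affine isometries, and the canonical map is equivariant.

For a metric space $M$, the {\em Lipschitz-free space} $\F(M)$ is the completion of $\Mol(M)$ in the norm $\sup\{\langle f,v\rangle\colon f\mbox{ is 1-Lipschitz}\}$. Its canonical map is isometric, its dual is the space of Lipschitz functions vanishing at $o$, and $\F(M^\prime)$ is isometrically a subspace of $\F(M)$ whenever $M^\prime\subseteq M$. See \cite{weaver}.

Finite products of metric spaces carry the maximum metric. Standard facts about cotype can be found in \cite{DJT}.

\section{Averaging seminorms}

The next statement is a variant of the averaging argument of \cite{pestov}.

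\begin{proposition}
\label{p:average}
Let $E$ have cotype $q$ with constant $C$, and suppose that every finite metric space admits a map into $E$ with moduli $(\rho_1,\rho_2)$. Then one can assign a number $N(v)$ to each molecule $v$ on each metric space $M$ so that
\begin{enumerate}
\item[(i)] $N$ is a seminorm on $\Mol(M)$ of cotype $q$ with constant $C$;
\item[(ii)] $\rho_1(d(x,y))\leq N(\delta_x-\delta_y)\leq\rho_2(d(x,y))$ for $x\neq y$;
\item[(iii)] $N(i_\ast v)=N(v)$ for every isometric embedding $i$ of the support of $v$ into a metric space.
\end{enumerate}
\end{proposition}

\begin{pf}
For a finite $A\subseteq\Ur$, take $B$ as in Theorem \ref{th:sv} and a map $\phi\colon B\to E$ with the given moduli. Let $G$ be the isometry group of $B$, and put
\[N_A(v)=\Big(\frac1{\abs G}\sum_{g\in G}\Big\Vert\sum_xv(x)\phi(gx)\Big\Vert^q\Big)^{1/q},\qquad v\in\Mol(A).\]
This seminorm satisfies (i) and (ii). It satisfies (iii) for maps $i$ with values in $A$, since these extend to elements of $G$. By (ii), $N_A(v)$ is bounded independently of $A$ for each fixed $v$.

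Let $N$ be the pointwise limit of $N_A$ along an ultrafilter that contains all the sets $\{A\colon A\supseteq A_0\}$, where $A_0\subseteq\Ur$ is finite. Then $N$ has the three properties on $\Mol(\Ur)$. For a molecule on any other metric space, define $N$ by embedding its support isometrically into $\Ur$. By (iii) the embedding is immaterial. Properties (i) and (ii) persist, as each instance of them involves only finitely many points. \qed
\end{pf}

\section{Non-existence of embeddings}

We begin with an estimate on a discrete cube. It belongs to the circle of smoothing arguments of Bourgain \cite{bourgain} and of \cite{MN,GMN}. The particular measure used here lets us compare two opposite faces of the cube with no approximation error.

For an integer $R\geq1$, consider the probability measure
\[\beta_R=\frac13\delta_0+\frac13\delta_R+\frac1{3R}\sum_{j=0}^{R-1}\delta_j.\]

\begin{lemma}
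\label{l:faces}
Let $N$ be a seminorm on $\Mol(\{0,\ldots,R\}^k)$ such that $N(\delta_x-\delta_y)\leq\eta$ whenever $\norm{x-y}_\infty\leq1$. Put
\[w_j=\beta_R^{\otimes(j-1)}\otimes(\delta_0-\delta_R)\otimes\beta_R^{\otimes(k-j)},\qquad j=1,\ldots,k.\]
Then $N(\sum_j\e_jw_j)\leq3\eta(\sqrt k+R)$ for every $\e\in\{-1,1\}^k$.
\end{lemma}

\begin{pf}
Define on $\R$ a probability density $\pi$ and a map $\theta$ by
\[\pi(t)=\frac1{3R}\exp\Big(-\frac{{\mathrm{dist}}(t,[0,R])}R\Big),\qquad\theta(t)=\big\lfloor\min\{\max\{t,0\},R\}\big\rfloor.\]
The derivative $\pi^\prime$ equals $\pi/R$ on $(-\infty,0)$, zero on $(0,R)$, and $-\pi/R$ on $(R,\infty)$. Therefore $\theta$ pushes $\pi\,dt$ forward to $\beta_R$, and $\pi^\prime dt$ to $(\delta_0-\delta_R)/(3R)$.

For $x\in\R^k$, put $\Pi(x)=\prod_j\pi(x_j)$ and let $g(x)$ be the point mass at $(\theta(x_1),\ldots,\theta(x_k))$. Then $N(g(x)-g(y))\leq\eta$ if $\norm{x-y}_\infty\leq1$, and
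\[\sum_j\e_jw_j=3R\int_{\R^k}g\,\partial_\e\Pi\,dx,\qquad\mbox{where }\partial_\e=\sum_j\e_j\partial_j.\]
With respect to the measure $\Pi\,dx$, the functions $\pi^\prime(x_j)/\pi(x_j)$ are independent, have mean zero, and are bounded by $1/R$. The Cauchy--Schwarz inequality gives $\int\abs{\partial_\e\Pi}\,dx\leq\sqrt k/R$.

Let $\bar g(x)=\int_0^1g(x+t\e)\,dt$. Since $N(g(x)-\bar g(x))\leq\eta$, we have
\[N\Big(\int(g-\bar g)\,\partial_\e\Pi\,dx\Big)\leq\eta\sqrt k/R.\]
On the other hand,
\[\int\bar g\,\partial_\e\Pi\,dx=\int g(x)\big(\Pi(x)-\Pi(x-\e)\big)dx=\int\big(g(x)-g(x+\e)\big)\Pi(x)\,dx,\]
and the seminorm of this molecule is at most $\eta$. Add the two estimates. \qed
\end{pf}

\begin{theorem}
\label{th:obstruction}
Let $E$ have cotype $q$ with constant $C$, and suppose that every finite metric space admits a map into $E$ with moduli $(\rho_1,\rho_2)$. Then for all $0<s\leq t$ and every integer $m\geq1$,
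\[\rho_1(t)\leq2\rho_2(s)+24C\rho_2(s/m)\sum_{j=0}^J(2^jm)^{1-2/q},\qquad J=\lfloor\log_2(t/s)\rfloor.\]
\end{theorem}

\begin{pf}
The hypothesis survives a simultaneous rescaling of the arguments of $\rho_1$ and $\rho_2$, so we may assume that $s=m$. Let $N$ be given by Proposition \ref{p:average}. For an integer $R\geq1$, denote $Q_R=\{0,\ldots,R\}^{R^2-1}$, and let $\mu_R$ be the product of $R^2-1$ copies of $\beta_R$.

We claim that for any two points $z,z^\prime$ of any metric space,
\begin{equation}
d(z,z^\prime)\leq2R\ \Longrightarrow\ N\big((\delta_z-\delta_{z^\prime})\otimes\mu_R\big)\leq12C\rho_2(1)R^{1-2/q}.
\label{eq:step}
\end{equation}
Suppose first that $d(z,z^\prime)=R$. Then our molecule is an isometric image of each of the molecules $w_1,\ldots,w_k$ of Lemma \ref{l:faces}, with $k=R^2$. By that lemma and the cotype inequality,
\[R^{2/q}N\big((\delta_z-\delta_{z^\prime})\otimes\mu_R\big)=\Big(\sum_jN(w_j)^q\Big)^{1/q}\leq6C\rho_2(1)R.\]
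In general, adjoin to $\{z,z^\prime\}$ a point at distance $R$ from both, and use the triangle inequality. This proves (\ref{eq:step}).

Now let $R_j=2^jm$, so that $t\leq2R_J$. We work in the space $\{0,t\}\times Q_{R_0}\times\cdots\times Q_{R_J}$. For $-1\leq j\leq J$ put
\[\nu_j=\mu_{R_0}\otimes\cdots\otimes\mu_{R_j}\otimes\delta_0\otimes\cdots\otimes\delta_0,\]
a measure on $Q_{R_0}\times\cdots\times Q_{R_J}$. Let $b\in\{0,t\}$. The molecule $\delta_b\otimes(\nu_0-\nu_{-1})$ is an average of molecules $\delta_x-\delta_y$ with $d(x,y)\leq s$, so its seminorm is at most $\rho_2(s)$.

For $0\leq j<J$, single out the factor $Q_{R_j}$. Then $\delta_b\otimes(\nu_{j+1}-\nu_j)$ becomes an average of molecules $(\delta_z-\delta_{z^\prime})\otimes\mu_{R_j}$, where $z,z^\prime$ belong to the product of the other factors and differ only in $Q_{R_{j+1}}$. As $d(z,z^\prime)\leq R_{j+1}=2R_j$, the estimate (\ref{eq:step}) applies with $R=R_j$. In the same way it applies to $(\delta_0-\delta_t)\otimes\nu_J$ with $R=R_J$.

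Finally, $\delta_0\otimes\nu_{-1}$ and $\delta_t\otimes\nu_{-1}$ are point masses at distance $t$. Pass from the first to the second through
\[\delta_0\otimes\nu_0,\ \ldots,\ \delta_0\otimes\nu_J,\ \delta_t\otimes\nu_J,\ \ldots,\ \delta_t\otimes\nu_0,\]
and add up the estimates. \qed
\end{pf}

\begin{corollary}
\label{c:nonuniform}
The Urysohn space has no uniform embedding into a Banach space of cotype $2$. Neither has the unit ball of $c_0$, or of any Banach space without finite cotype.
\end{corollary}

\begin{pf}
Take $q=2$ in Theorem \ref{th:obstruction}, let $m\to\infty$, and then let $s\to0$. We see that $\rho_2(0+)=0$ forces $\rho_1\equiv0$. This proves the first assertion.

By the Maurey--Pisier theorem, a space without finite cotype contains every $\ell_\infty^n$ with distortion at most $2$. Hence every finite metric space maps into its unit ball with moduli $(\frac12\min\{t,1\},\min\{t,1\})$. Composing with a uniform embedding of the ball would give common moduli with $\rho_1>0$ and $\rho_2(0+)=0$. \qed
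\end{pf}

\section{Existence of embeddings: cotype greater than two}

The two devices of this section, Riesz products and a decomposition by infimal convolutions, were used for the same purpose by Cheng and Liu \cite{CL}. What we add is that each function is decomposed along its own sequence of scales, chosen according to its coefficient. This reaches the endpoint exponent and allows general moduli.

For $\e\in\{-1,1\}^k$ and $b\in\R^k$, let
\[\Phi_\e(b)={\mathrm{Im}}\prod_{i=1}^k\big(1+\sqrt{-1}\,\e_ib_i\big).\]
Then $\Ex\e_i\Phi_\e(b)=b_i$. On the Euclidean unit ball, the function $\Phi_\e$ and its first partial derivatives are bounded by $\prod_i(1+b_i^2)^{1/2}\leq\sqrt e$. Therefore
\begin{equation}
\abs{\Phi_\e(b)-\Phi_\e(b^\prime)}\leq\sqrt e\,\min\{2,\norm{b-b^\prime}_1\}\qquad\mbox{if }\norm b_2,\norm{b^\prime}_2\leq1.
\label{eq:riesz}
\end{equation}

\begin{theorem}
\label{th:q}
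Let $2<q<\infty$ and $\alpha=1-2/q$. Let $\omega$ be a positive non-decreasing function on $(0,\infty)$ such that $\omega(t)/t^\alpha$ is non-increasing, and put $\omega(0)=0$. Then for every metric space $(M,d)$ the space $\F(M,\omega\circ d)$ has cotype $q$, with a constant depending only on $q$.
\end{theorem}

\begin{pf}
The function $\omega$ is continuous on $(0,\infty)$, and $\omega(t)/t$ is non-increasing. In particular, $\omega\circ d$ is a metric.

Let $v_1,\ldots,v_k$ be molecules. We may assume that $M$ is finite and has at least two points. Choose functions $f_i$, 1-Lipschitz for $\omega\circ d$ and vanishing at a base point, with $\langle f_i,v_i\rangle=\norm{v_i}$. Let $q^\prime=q/(q-1)=2/(1+\alpha)$, and let $a_i>0$ satisfy $\sum_ia_i^{q^\prime}=1$. Put $\lambda_i=a_i^{-1/(1+\alpha)}\geq1$. Then
\begin{equation}
\sum_ia_i^2\lambda_i^{2\alpha}=\sum_ia_i\lambda_i^{\alpha-1}=\sum_ia_i^{q^\prime}=1.
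\label{eq:balance}
\end{equation}

Take $s_0>0$ so small that no $\lambda_is_0$ exceeds the least positive distance in $M$. As long as $2\omega(s_n)<\omega(\diam M)$, choose $s_{n+1}$ with $\omega(s_{n+1})=2\omega(s_n)$. The process stops at some $s_m$, and $\omega(\diam M)\leq2\omega(s_m)$. Set $f_{i,m+1}=0$, and for $0\leq n\leq m$ define
\[f_{i,n}(x)=\min_{y\in M}\Big(f_i(y)+\frac{\omega(r)}r\,d(x,y)\Big),\qquad\mbox{where }r=\lambda_is_n.\]
Since $\omega(t)\leq\omega(r)\max\{1,t/r\}$, we have $f_{i,0}=f_i$ and
\[0\leq f_i-f_{i,n}\leq\omega(r)\leq\lambda_i^\alpha\omega(s_n).\]
Moreover, the Lipschitz constant of $f_{i,n}$ for $d$ is at most $\omega(r)/r\leq\lambda_i^{\alpha-1}\omega(s_n)/s_n$. Note also that $\abs{f_i}\leq2\omega(s_m)$. Hence, for $0\leq n\leq m$, the difference $f_{i,n}-f_{i,n+1}$ is bounded by $3\lambda_i^\alpha\omega(s_n)$ and has Lipschitz constant at most $2\lambda_i^{\alpha-1}\omega(s_n)/s_n$. By (\ref{eq:balance}), the map
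\[g_n=\frac1{3\omega(s_n)}\big(a_i(f_{i,n}-f_{i,n+1})\big)_{i\leq k}\colon M\to\R^k\]
satisfies $\norm{g_n(x)}_2\leq1$ and $\norm{g_n(x)-g_n(y)}_1\leq d(x,y)/s_n$.

Put $F_\e=\sum_{n=0}^m3\omega(s_n)\,\Phi_\e\circ g_n$. Then $\Ex\e_iF_\e=a_if_i$. If $d(x,y)=t>0$, then by (\ref{eq:riesz})
\[\abs{F_\e(x)-F_\e(y)}\leq3\sqrt e\,\Big(2\sum_{s_n\leq t}\omega(s_n)+t\sum_{s_n>t}\frac{\omega(s_n)}{s_n}\Big).\]
The first sum is at most $2\omega(t)$. Since $s_{n+1}\geq2^{1/\alpha}s_n$, the terms of the second sum decrease at least geometrically, with ratio $2^{1-1/\alpha}<1$, and the first of them is at most $\omega(t)/t$. So $F_\e$ is $C$-Lipschitz for $\omega\circ d$, where $C$ depends only on $\alpha$. Consequently,
\[\sum_ia_i\norm{v_i}=\Ex\Big\langle F_\e,\sum_i\e_iv_i\Big\rangle\leq C\,\Ex\Big\Vert\sum_i\e_iv_i\Big\Vert.\]
It remains to take the supremum over $(a_i)$. \qed
\end{pf}

\section{\label{s:two}Existence of embeddings: cotype two}

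The logarithm of a metric satisfies the ultrametric inequality up to an additive constant, and this is all that we will use. Call a symmetric function $u\colon M\times M\to\Z$ a {\em hyperbolic kernel} if for all $x,y,z\in M$
\[u(x,x)\leq u(x,y),\qquad u(x,z)\leq\max\{u(x,y),u(y,z)\}+1.\]
Write $D(x,y)=2u(x,y)-u(x,x)-u(y,y)$ and $u(x,P)=\min_{p\in P}u(x,p)$.

Let $P\subseteq M$ be finite and non-empty, and let $t\in\Z$. Join $p,p^\prime\in P$ by an edge if $u(p,p^\prime)\leq t+1$. The non-empty sets of the form $\{x\in M\colon u(x,P^\prime)\leq t\}$, where $P^\prime$ is a connected component of this graph, will be called the {\em $t$-clusters} of $P$. They are pairwise disjoint, and their union is $\{x\colon u(x,P)\leq t\}$.

Call a function $r\colon M\to\Z\cup\{+\infty\}$ {\em tame} if $r(z)\leq\max\{r(x),u(x,z)\}+1$ for all $x,z$. For example, $u(\cdot,P)$ is tame. Part (i) of the next lemma is the estimate underlying Gromov's tree approximation \cite{gromov}.

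\begin{lemma}
\label{l:clusters}
\begin{enumerate}
\item[(i)] If $x$ and $z$ lie in the same $t$-cluster of $P$, then $u(x,z)\leq t+1+\lceil\log_2(\abs P+1)\rceil$.
\item[(ii)] If $r$ is tame, $u(x,z)<t$ and $r(x)\notin\{t,t+1\}$, then $r(x)\leq t$ if and only if $r(z)\leq t$.
\item[(iii)] If $u(x,z)<t$ and $u(x,P)\notin\{t,t+1\}$, then either $x$ and $z$ lie in the same $t$-cluster of $P$, or neither lies in any.
\end{enumerate}
\end{lemma}

\begin{pf}
(i) The points are joined by a chain of at most $\abs P+1$ steps, with $u\leq t+1$ at each step. Bisect the chain repeatedly.

(ii) If $r(x)\leq t-1$, then $r(z)\leq t$. If $r(z)\leq t$, then $r(x)\leq t+1$.

(iii) If $u(x,p)\leq t-1$ for some $p\in P$, then $u(z,p)\leq t$. Otherwise $u(x,P)\geq t+2$, and (ii) applies. \qed
\end{pf}

For a molecule $v$, put
\[\norm v_P=\sum_{t\in\Z}\ \sum_{T\ \mbox{\scriptsize a $t$-cluster of }P}\abs{v(T)}.\]
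The sum is finite: for small $t$ no cluster meets the support of $v$, and for large $t$ a single cluster contains it. Define
\begin{equation}
N_n(v)=\sup_{1\leq\abs P\leq2^n}\norm v_P,\qquad\norm v=\norm v_1+\sum_{n=0}^\infty2^{-n/4}N_n(v).
\label{eq:norm}
\end{equation}

Each seminorm $\norm\cdot_P$ is of $\ell^1$ type, but a supremum of such seminorms need not have any cotype. The point of the following proof is that the clusters of many different sets $P_i$ can be merged. If a place is near only a $4^{-l}$ fraction of the sets, then it contributes with a factor $2^{-l}$. The places near a larger fraction are captured by a single set, about $4^l$ times bigger than each $P_i$, and the weights in (\ref{eq:norm}) charge only about $2^{l/2}$ for this. Sorting scales by mass in this way is reminiscent of measured descent \cite{KLMN}.

\begin{theorem}
\label{th:2}
For every hyperbolic kernel $u$, formula (\ref{eq:norm}) defines a norm on $\Mol(M)$ that has cotype $2$ with an absolute constant. It is invariant under all permutations of $M$ preserving $u$, and
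\[2+\tfrac12D(x,y)\leq\norm{\delta_x-\delta_y}\leq44+7D(x,y)\qquad\mbox{for }x\neq y.\]
\end{theorem}

\begin{pf}
{\em Step 1: distances.} By Lemma \ref{l:clusters}(iii), the values $t>u(x,y)$ contribute at most $4$ to $\norm{\delta_x-\delta_y}_P$. A point $x$ can lie in a $t$-cluster only if $t\geq u(x,x)$, so the values $t\leq u(x,y)$ contribute at most $D(x,y)+2$. Thus
\begin{equation}
\norm{\delta_x-\delta_y}_P\leq D(x,y)+6\qquad\mbox{for all }P.
\label{eq:upper}
\end{equation}
As $\sum_n2^{-n/4}<7$, the upper bound follows, and (\ref{eq:norm}) is finite on all molecules. For the lower bound, note that $\norm{\delta_x-\delta_y}_{\{x\}}=u(x,y)-u(x,x)$, and similarly for $\{y\}$. Invariance is clear.

{\em Step 2: decomposition by mass.} Let $v_1,\ldots,v_k$ be non-zero molecules, and let $S$ be the union of their supports. Put $w=\sum_i\e_iv_i$, and regard $V=(v_1,\ldots,v_k)$ as an $\R^k$-valued measure. By Khintchine's inequality,
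\begin{equation}
\norm{V(T)}_2\leq2\,\Ex\abs{w(T)}\qquad\mbox{for every }T\subseteq M.
\label{eq:khin}
\end{equation}
Fix $n$, non-empty sets $P_i$ with $\abs{P_i}\leq2^n$, and numbers $a_i>0$ with $\sum_ia_i^2=1$. Let $h_{i,t}$ equal $\sgn v_i(T)$ on each $t$-cluster $T$ of $P_i$, and zero outside these clusters. The maps $h_t=(a_ih_{i,t})_{i\leq k}\colon M\to\R^k$ vanish for all but finitely many $t$, and
\begin{equation}
\sum_ia_i\norm{v_i}_{P_i}=\sum_t\sum_{x\in S}\langle h_t(x),V(x)\rangle.
\label{eq:pairing}
\end{equation}

Define the mass
\[m_t(x)=\sum\{a_i^2\colon u(x,P_i)\leq t\},\]
so that $\norm{h_t(x)}_2^2\leq m_t(x)$. Put $r_0\equiv+\infty$, and $r_l(x)=\min\{t\colon m_t(x)>4^{-l}\}$ for $l\geq1$. Each $r_l$ is tame, because $u(x,P_i)\leq r_l(x)$ implies $u(z,P_i)\leq\max\{r_l(x),u(x,z)\}+1$. For $l\geq0$, let
\[h_t^l(x)=\begin{cases}h_t(x)&\mbox{if }r_{l+1}(x)\leq t<r_l(x),\\ 0&\mbox{otherwise.}\end{cases}\]
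The condition in the first line says that $4^{-l-1}<m_t(x)\leq4^{-l}$. Hence $h_t=\sum_lh_t^l$, the sum being finite, and $\norm{h_t^l(x)}_2\leq2^{-l}$.

{\em Step 3: merging the sets $P_i$.} Fix $l$. We construct a set $Q\subseteq S$ with
\begin{equation}
\abs Q\leq2^{n+2l+2},\qquad u(x,Q)\leq r_{l+1}(x)+1\quad\mbox{for all }x\in S.
\label{eq:Q}
\end{equation}
Give each pair $(i,p)$ with $p\in P_i$ the weight $a_i^2$. The total weight is at most $2^n$, while each of the sets
\[W(x)=\{(i,p)\colon p\in P_i,\ u(x,p)\leq r_{l+1}(x)\}\]
has weight greater than $4^{-l-1}$. Go through $S$ in order of non-decreasing $r_{l+1}$, and put $x$ into $Q$ if $W(x)$ is disjoint from $W(y)$ for all $y$ chosen earlier. Then $\abs Q\leq2^n4^{l+1}$. For every $x\in S$, the set $W(x)$ meets $W(y)$ for some $y\in Q$ with $r_{l+1}(y)\leq r_{l+1}(x)$, possibly $y=x$. Hence $u(x,y)\leq r_{l+1}(x)+1$, and (\ref{eq:Q}) holds.

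Let $L=n+2l+5$. By Lemma \ref{l:clusters}(i), any two points of a $(t-L)$-cluster of $Q$ satisfy $u(x,z)<t$. For each $t$ and each such cluster $T$, pick a point $z_T\in T$. Let $g_t$ equal $h_t^l(z_T)$ on $T$, and zero outside these clusters. By (\ref{eq:khin}),
\begin{equation}
\sum_t\sum_{x\in S}\langle g_t(x),V(x)\rangle\leq2^{-l}\sum_t\sum_T\norm{V(T)}_2\leq2^{1-l}\,\Ex N_{n+2l+2}(w).
\label{eq:mainterm}
\end{equation}

{\em Step 4: the error.} We claim that for every $x\in S$
\begin{equation}
\Big\Vert\sum_t\big(h_t^l(x)-g_t(x)\big)\Big\Vert_2\leq(L+13)\,2^{-l}.
\label{eq:error}
\end{equation}
Divide the values of $t$ into three groups.

(a) The values $t<u(x,Q)+L$. Here $g_t(x)=0$, and $h_t^l(x)\neq0$ requires $t\geq r_{l+1}(x)\geq u(x,Q)-1$. There are at most $L+1$ such values, and they contribute at most $(L+1)2^{-l}$.

(b) The remaining values for which $r_l(x)$ or $r_{l+1}(x)$ belongs to $\{t,t+1\}$. There are at most four of them, and they contribute at most $8\cdot2^{-l}$.

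(c) All other values. Now $g_t(x)=h_t^l(z)$ for a point $z$, depending on $t$, with $u(x,z)<t$. By Lemma \ref{l:clusters}(ii), the condition $r_{l+1}\leq t<r_l$ holds either at both of $x,z$ or at neither. In the latter case the term is zero. In the former case $t+1<r_l(x)$, and the $i$-th coordinate of the term is $a_i(h_{i,t}(x)-h_{i,t}(z))$. By Lemma \ref{l:clusters}(iii), this vanishes unless $u(x,P_i)\in\{t,t+1\}$. So the $i$-th coordinate of the sum over the whole group is at most $4a_i$ in absolute value, and it vanishes unless $u(x,P_i)<r_l(x)$. The numbers $a_i^2$ with such $i$ add up to at most $4^{-l}$, by the definition of $r_l$. Hence this group contributes at most $4\cdot2^{-l}$, and (\ref{eq:error}) is proved.

{\em Step 5: summation.} By (\ref{eq:khin}), $\sum_x\norm{V(x)}_2\leq2\,\Ex\norm w_1$. Combine this with (\ref{eq:pairing}), (\ref{eq:mainterm}) and (\ref{eq:error}), sum over $l$, and take the supremum over $(P_i)$ and $(a_i)$. The result is
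\[\Big(\sum_iN_n(v_i)^2\Big)^{1/2}\leq\sum_{l=0}^\infty2^{1-l}\,\Ex N_{n+2l+2}(w)+(4n+80)\,\Ex\norm w_1.\]
We also have $(\sum_i\norm{v_i}_1^2)^{1/2}\leq\sum_x\norm{V(x)}_2\leq2\,\Ex\norm w_1$, and
\[\sum_n2^{-n/4}N_{n+2l+2}(w)\leq2^{(l+1)/2}\norm w.\]
Minkowski's inequality now gives
\[\Big(\sum_i\norm{v_i}^2\Big)^{1/2}\leq\Big(2+\sum_{l=0}^\infty2^{(3-l)/2}+\sum_{n=0}^\infty(4n+80)2^{-n/4}\Big)\,\Ex\norm w.\]
Both series converge. \qed
\end{pf}

\begin{remark}
If a metric space is $\delta$-hyperbolic in the sense of Gromov, with $\delta>0$ and Gromov product $(x\vert y)_o$, then $u(x,y)=\lfloor-(x\vert y)_o/\delta\rfloor$ is a hyperbolic kernel, and $\abs{D-d/\delta}\leq2$. So every hyperbolic space embeds quasi-isometrically into a Banach space of cotype $2$. No assumption of bounded geometry is needed.
\end{remark}

\section{The possible moduli}

\begin{theorem}
\label{th:main}
Let $2\leq q<\infty$, and let $\rho_1,\rho_2\colon(0,\infty)\to[0,\infty)$ be non-decreasing. The following are equivalent.
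\begin{enumerate}
\item[(a)] For some $c>0$, the Urysohn space admits a map with moduli $(c\rho_1,\rho_2)$ into a Banach space of cotype $q$.
\item[(b)] For some $K>0$ and all $0<s\leq t$, the inequality (\ref{eq:q}) holds if $q>2$, and the inequality (\ref{eq:2}) holds if $q=2$.
\item[(c)] For some $c>0$, every metric space $M$ admits a map with moduli $(c\rho_1,\rho_2)$ into a Banach space of cotype $q$, equivariant for an action of the isometry group of $M$ by affine isometries.
\end{enumerate}
\end{theorem}

\begin{pf}
Clearly (c) implies (a). To get (b) from (a), apply Theorem \ref{th:obstruction}. If $q>2$, take $m=1$ and sum the geometric series. If $q=2$, let $m\to\infty$ and use $\rho_2(0+)\leq\rho_2(s)$.

Assume (b). If $\rho_1\equiv0$, a constant map will do, so suppose this is not the case. For $q>2$, put $\alpha=1-2/q$ and
\begin{equation}
\omega(t)=\inf_{s>0}\ \max\{1,t/s\}^\alpha\rho_2(s).
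\label{eq:regular}
\end{equation}
Then $\omega$ is non-decreasing, $\omega(t)/t^\alpha$ is non-increasing, and $\rho_1/K\leq\omega\leq\rho_2$. In particular, $\omega$ is positive somewhere, and therefore everywhere. By Theorem \ref{th:q}, the canonical map of $M$ into $\F(M,\omega\circ d)$ is as required.

For $q=2$, the inequality (\ref{eq:2}) forces $\rho_2(0+)>0$, and we normalize so that $\rho_2(0+)=1$. Put
\[\omega(t)=\inf_{s>0}\big(\rho_2(s)+\max\{0,\log_2(t/s)\}\big).\]
This function is non-decreasing and satisfies
\[\omega\geq1,\qquad\omega(2t)\leq\omega(t)+1,\qquad\rho_1/K\leq\omega\leq\rho_2.\]
Hence the formulas $u(x,x)=0$ and $u(x,y)=\lfloor\omega(d(x,y))\rfloor$, $x\neq y$, define a hyperbolic kernel, invariant under isometries. For the norm of Theorem \ref{th:2},
\[\omega(d(x,y))\leq\norm{\delta_x-\delta_y}\leq58\,\omega(d(x,y)).\]
Divide the norm by $58$ and take the canonical map. \qed
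\end{pf}

\begin{corollary}
\label{c:coarse}
Every metric space embeds coarsely into a Banach space of cotype $2$. In particular, there is a Banach space into which $c_0$ embeds coarsely but not uniformly.
\end{corollary}

\begin{pf}
The functions $\rho_1(t)=\rho_2(t)=\log_2(2+t)$ satisfy (\ref{eq:2}). The second assertion follows from Corollary \ref{c:nonuniform}. \qed
\end{pf}

The next two statements are read off from Theorems \ref{th:main} and \ref{th:q}.

\begin{corollary}
A coarse embedding of $\Ur$ into a Banach space of cotype $q$ satisfies, as $t\to\infty$, the bound $\rho_1(t)=O(t^{1-2/q})$ if $q>2$, and $\rho_1(t)=O(\log t)$ if $q=2$. Both rates are attained. \qed
\end{corollary}

\begin{corollary}
Let $0<\alpha<1$. The snowflake $(\Ur,d^\alpha)$ has a bi-Lipschitz embedding into a Banach space of cotype $q$ if and only if $q\geq2/(1-\alpha)$. The spaces $\F(\Ur,d^\alpha)$ and $\F(c_0,d^\alpha)$ have cotype $q$ exactly for these $q$. \qed
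\end{corollary}

\begin{remark}
By Corollary \ref{c:coarse}, every family of expanders embeds coarsely into a space of cotype $2$. Applying Theorem \ref{th:main}(c) to a proper left-invariant metric, we see that every countable group acts properly by affine isometries on such a space.

A space that coarsely contains $\Ur$ has no sharp metric cotype of any order \cite{MN,EMN}. Thus the conjecture of \cite{MN,GMN} on the scaling parameter in metric cotype, which fails for $q>2$ by \cite{CL}, fails for $q=2$ as well. For $L_1$ it is true \cite{CWX}.
\end{remark}

\section{\label{s:dual}Embeddings into separable duals}

By Kalton's theorem \cite{kalton07}, our target spaces cannot be reflexive. We now show that, if equivariance is given up, they can be separable duals. That $c_0$ embeds coarsely into some separable dual is Sari's theorem \cite{sari}. The only novelty claimed here is the control of cotype.

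We first reduce to bounded sets by a standard gluing (cf. \cite{kalton04,BaL}).

\begin{lemma}
\label{l:glue}
Let $X$ be a Banach space, $M\subseteq X$ and $\lambda\geq1$. Suppose that every bounded subset of $M$ lies in a subspace of $X$ that is $\lambda$-isomorphic to a separable dual. Then $M$ has a bi-Lipschitz embedding into a separable dual that has cotype $q$ whenever $X$ does.
\end{lemma}

\begin{pf}
For $j\geq0$, let $X_j$ be such a subspace for the set $\{x\in M\colon\norm x\leq2^{j+1}\}$. The $\ell^2$-sum of the $X_j$ is isomorphic to a separable dual and inherits every cotype of $X$.

Let $(\chi_j)_{j\geq0}$ be the piecewise affine partition of unity on $[0,\infty)$ with nodes $1,2,4,\ldots$, where $\chi_j(2^j)=1$ and $\chi_0=1$ on $[0,1]$. The function $\chi_j$ is $2^{1-j}$-Lipschitz and vanishes beyond $2^{j+1}$, so the map $x\mapsto\chi_j(\norm x)x$ is $5$-Lipschitz. Put $\psi(x)=(\chi_j(\norm x)x)_j$. The vector $\psi(x)-\psi(y)$ has at most four non-zero coordinates, and they add up to $x-y$. Hence $\psi$ is bi-Lipschitz. \qed
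\end{pf}

Let $H$ be the set of convergent sequences $z$ with $z_i\geq z_\infty\geq0$ for all $i$, where $z_\infty=\lim z_i$. Equip it with the supremum metric $d$. It is separable and contains the positive cone $c_0^+$, into which $\Ur$ has a bi-Lipschitz embedding by Aharoni's theorem \cite{aharoni}.

For a cofinite set $A\subseteq\N$, put $G_A(z)=\sup_{i\in A}z_i$. Let $\tau$ be the weakest topology on $H$ in which these countably many functions are continuous. Since $z_i=\lim_mG_{\{i\}\cup(m,\infty)}(z)$, we have
\begin{equation}
d(z,z^\prime)=\sup_A\abs{G_A(z)-G_A(z^\prime)}.
\label{eq:lsc}
\end{equation}
So $\tau$ is metrizable, and $d$ is $\tau$-lower semicontinuous.

\begin{lemma}
\label{l:compact}
The balls $K_R=\{z\in H\colon d(z,0)\leq R\}$ are $\tau$-compact. The integer-valued sequences in $K_R$ form a countable $\tau$-compact set.
\end{lemma}

\begin{pf}
Given a sequence $z^\nu$ in $K_R$, pass to a subsequence such that $z_i^\nu\to\xi_i$ for all $i$ and $G_A(z^\nu)\to\gamma_A$ for all $A$. Put $\gamma=\lim_m\gamma_{(m,\infty)}$ and $z_i=\max\{\xi_i,\gamma\}$. Since $\xi_i\leq\gamma_{(i-1,\infty)}$, we have $z_i\to\gamma$, and so $z\in K_R$. For all large $m$,
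\[\gamma_A=\max\Big\{\max_{i\in A,\ i\leq m}\xi_i,\ \gamma_{(m,\infty)}\Big\}.\]
Letting $m\to\infty$ gives $\gamma_A=G_A(z)$, so $z^\nu\to z$. If all $z^\nu$ are integer-valued, then so is $z$. Integer-valued convergent sequences are eventually constant, so there are countably many of them. \qed
\end{pf}

\begin{theorem}
\label{th:dual2}
There are a separable dual Banach space $E$ of cotype $2$ and a coarse embedding $\phi\colon\Ur\to E$ such that $\norm{\phi(x)-\phi(y)}$ is comparable to $\log d(x,y)$ for all large $d(x,y)$.
\end{theorem}

\begin{pf}
On the set $H_\Z$ of integer-valued members of $H$, define a hyperbolic kernel by
\[u(z,z^\prime)=\lceil\log_2(1+\Delta(z,z^\prime))\rceil,\qquad\Delta(z,z^\prime)=\max\{d(z,z^\prime),z_\infty,z^\prime_\infty\}.\]
Let $X$ be the completion of $\Mol(H_\Z)$ in the norm (\ref{eq:norm}). Map $\Ur$ into $c_0^+$, take integer parts of the coordinates, and apply the canonical map. By Theorem \ref{th:2}, this is a coarse embedding into $X$ with logarithmic moduli. Bounded subsets of its image come from the sets $K=K_R\cap H_\Z$. By Lemma \ref{l:glue}, it is enough to show that the closure $X_K$ of $\Mol(K)$ in $X$ is $114$-isomorphic to a separable dual.

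By (\ref{eq:upper}), the seminorms $\norm\cdot_P$ on $\Mol(K)$ are dominated by a common multiple of $\norm\cdot_1$. Hence $X_K$ consists of the elements of $\ell^1(K)$ with sum zero, and its norm is still given by (\ref{eq:norm}). Since $K$ is countable and compact, $X_K$ is isomorphic to the dual of $C(K)/\R$. Suppose that $v_\nu\to v$ in the corresponding weak$^\ast$ topology, and that $\norm{v_\nu}\leq1$. Then $\norm v_1\leq1$. We will show that $\norm v\leq114$.

Fix a finite $P\subseteq H_\Z$, and choose $m$ so that every $p\in P$ is constant beyond the index $m$. For $z\in K$, put
\[\sigma(z)=G_{(m,\infty)}(z),\qquad\hat z_i=\max\{z_i,\sigma(z)\}=G_{\{i\}\cup(m,\infty)}(z).\]
The map $z\mapsto\hat z$ of $K$ into itself is $\tau$-locally constant. For $p\in P$ we have
\[\Delta(z,\hat z)=\sigma(z)\leq\min\{2\Delta(z,p),\Delta(\hat z,p)\},\]
and the kernel inequality gives $\abs{u(z,p)-u(\hat z,p)}\leq2$.

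Let $f=\sum_t\sum_T\sgn v(T)\cdot{\mathbf 1}_T$, where $T$ runs over the $t$-clusters of $P$. Only finitely many $t$ contribute. If $t\geq u(z,P)+2$, then $z$ and $\hat z$ lie in the same $t$-cluster, and if $t<u(z,P)-2$, then neither lies in any. Therefore the $\tau$-continuous function $g(z)=f(\hat z)$ satisfies $\abs{f-g}\leq8$ on $K$. It follows that
\[\norm v_P=\langle f,v\rangle\leq\lim_\nu\langle g,v_\nu\rangle+8\leq\liminf_\nu\norm{v_\nu}_P+16.\]
Thus $N_n(v)\leq\liminf_\nu N_n(v_\nu)+16$ for all $n$, and Fatou's lemma gives $\norm v\leq1+1+7\cdot16=114$.

The weak$^\ast$ topology is metrizable on bounded sets, so the weak$^\ast$ closure of the unit ball of $X_K$ lies in the ball of radius $114$. This closure is the unit ball of the required dual norm. \qed
\end{pf}

For $q>2$ we follow Kalton's duality argument for free spaces \cite{kalton04}. It rests on a theorem of Petunin and Plichko \cite{PP}: if $X$ is a separable Banach space and $Y$ is a closed subspace of $X^\ast$ that separates the points of $X$ and consists of norm-attaining functionals, then $X$ is isometric to $Y^\ast$.

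\begin{theorem}
\label{th:dualq}
Let $\omega$ be continuous, non-decreasing and unbounded on $[0,\infty)$, with $\omega(0)=0$. Assume that $\omega(t)/t$ is non-increasing and tends to infinity as $t\to0$. Then $(\Ur,\omega\circ d)$ has a bi-Lipschitz embedding into a separable dual, which has cotype $q$ for every $q>2$ such that (\ref{eq:q}) holds with $\rho_1=\rho_2=\omega$.
\end{theorem}

\begin{pf}
For each such $q$, the function $\omega$ is equivalent to its regularization (\ref{eq:regular}), so $\F(H,\omega\circ d)$ has cotype $q$ by Theorem \ref{th:q}. By Lemma \ref{l:glue}, it suffices to show that the separable space $X=\F(K_R,\omega\circ d)$ is isometric to a dual.

Let $Y\subseteq X^\ast$ consist of the $\tau$-continuous functions $f$ for which the quotient $(f(x)-f(y))/\omega(d(x,y))$ tends to zero uniformly as $d(x,y)\to0$. This is a closed subspace. For a non-zero $f\in Y$, take pairs $(x_\nu,y_\nu)$ along which the quotient tends to $\norm f$. Their distances stay away from zero. By Lemma \ref{l:compact} we may assume that the pairs $\tau$-converge to some $(x,y)$. Then $f(x)>f(y)$, and by lower semicontinuity of $d$ the quotient at $(x,y)$ equals $\norm f$. So $f$ attains its norm.

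It remains to check that $Y$ is norming. Let $S\subseteq K_R$ be a finite set containing $0$, and let $g\colon S\to\R$ vanish at $0$ and have Lipschitz constant less than $1$ for $\omega\circ d$. By (\ref{eq:lsc}), there are a maximum $d^\prime$ of finitely many pseudometrics $\abs{G_A(x)-G_A(y)}$ and a number $\Lambda$ such that $g$ is 1-Lipschitz for the $\tau$-continuous pseudometric $\varrho=\min\{\omega\circ d^\prime,\Lambda d^\prime\}$. The function $x\mapsto\min_{p\in S}(g(p)+\varrho(x,p))$ extends $g$ and belongs to the unit ball of $Y$. Hence $Y$ norms all molecules, and therefore all of $X$. \qed
\end{pf}

The theorem applies to $\omega(t)=t^{1-2/q}$. It also applies to the function equal to $1/\ln(e/t)$ for $t\leq1$ and to $\ln(et)$ for $t\geq1$. Here $t\omega^\prime(t)/\omega(t)=1/(1+\abs{\ln t})$, so (\ref{eq:q}) holds for every $q>2$. This gives the following complement to Corollary \ref{c:nonuniform}.

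\begin{corollary}
There is a separable dual Banach space, of cotype $q$ for all $q>2$, into which $\Ur$ embeds by a map that is both a uniform and a coarse embedding. \qed
\end{corollary}

\section{Open questions}

(1) Corollary \ref{c:coarse} disposes of only one of the two implications between coarse and uniform embeddability. If a Banach space embeds uniformly into another, must it also embed coarsely?

\medskip
(2) Which Banach spaces embed uniformly into a space of cotype $2$? By Corollary \ref{c:nonuniform} they have finite cotype. We do not know the answer for $\ell^p$, $2<p<\infty$.

\medskip
(3) What is the smallest order of the scaling parameter in the metric cotype $q$ inequality that is valid for all Banach spaces of cotype $q$? Is it the order $n^{1/2+1/q}$, which appears in \cite{GMN} as a barrier for smoothing arguments?

\medskip
(4) Does $\Ur$ embed coarsely into a space of cotype $2$ that contains no copy of $\ell^1$?

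\begin{thebibliography}{99}

\bibitem{aharoni} I. Aharoni, \textit{Every separable metric space is Lipschitz equivalent to a subset of $c_0^+$,} Israel J. Math. \textbf{19} (1974), 284--291.

\bibitem{BaL} F. Baudier and G. Lancien, \textit{Embeddings of locally finite metric spaces into Banach spaces,} Proc. Amer. Math. Soc. \textbf{136} (2008), 1029--1033.

\bibitem{bourgain} J. Bourgain, \textit{Remarks on the extension of Lipschitz maps defined on discrete sets and uniform homeomorphisms,} in: Geometrical Aspects of Functional Analysis (1985/86), Lecture Notes in Math. \textbf{1267}, Springer, 1987, 157--167.

\bibitem{braga} B.M. Braga, \textit{Coarse and uniform embeddings,} J. Funct. Anal. \textbf{272} (2017), 1852--1875; arXiv:1512.03109.

\bibitem{BLPP} B.M. Braga, G. Lancien, C. Petitjean, and A. Proch\'azka, \textit{On Kalton's interlaced graphs and nonlinear embeddings into dual Banach spaces,} arXiv:1909.12132.

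\bibitem{CL} L. Cheng and C. Liu, \textit{A coarsely and uniformly universal Banach space with finite cotype,} arXiv:2612.09743.

\bibitem{CWX} Q. Cheng, Y. Wang, and B. Xiang, \textit{Sharp metric cotype inequalities for $L_1$ via nonlinear cut smoothing,} arXiv:2609.08749.

\bibitem{DJT} J. Diestel, H. Jarchow, and A. Tonge, \textit{Absolutely Summing Operators,} Cambridge Univ. Press, 1995.

\bibitem{eskenazis} A. Eskenazis, \textit{Average distortion embeddings, nonlinear spectral gaps, and a metric John theorem (after Assaf Naor),} Ast\'erisque \textbf{438} (2022), 295--333.

\bibitem{EMN} A. Eskenazis, M. Mendel, and A. Naor, \textit{Nonpositive curvature is not coarsely universal,} Invent. Math. \textbf{217} (2019), 833--886.

\bibitem{GMN} O. Giladi, M. Mendel, and A. Naor, \textit{Improved bounds in the metric cotype inequality for Banach spaces,} J. Funct. Anal. \textbf{260} (2011), 164--194.

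\bibitem{gromov} M. Gromov, \textit{Hyperbolic groups,} in: Essays in Group Theory, Springer, 1987, 75--263.

\bibitem{hrushovski} E. Hrushovski, \textit{Extending partial isomorphisms of graphs,} Combinatorica \textbf{12} (1992), 411--416.

\bibitem{kalton04} N.J. Kalton, \textit{Spaces of Lipschitz and H\"older functions and their applications,} Collect. Math. \textbf{55} (2004), 171--217.

\bibitem{kalton07} N.J. Kalton, \textit{Coarse and uniform embeddings into reflexive spaces,} Quart. J. Math. \textbf{58} (2007), 393--414.

\bibitem{KLMN} R. Krauthgamer, J.R. Lee, M. Mendel, and A. Naor, \textit{Measured descent: a new embedding method for finite metrics,} Geom. Funct. Anal. \textbf{15} (2005), 839--858.

\bibitem{lafforgue} V. Lafforgue, \textit{Propri\'et\'e (T) renforc\'ee banachique et transformation de Fourier rapide,} J. Topol. Anal. \textbf{1} (2009), 191--206.

\bibitem{MN} M. Mendel and A. Naor, \textit{Metric cotype,} Ann. of Math. \textbf{168} (2008), 247--298.

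\bibitem{naor} A. Naor, \textit{Uniform nonextendability from nets,} C. R. Math. Acad. Sci. Paris \textbf{353} (2015), 991--994.

\bibitem{pestov} V.G. Pestov, \textit{A theorem of Hrushovski--Solecki--Vershik applied to uniform and coarse embeddings of the Urysohn metric space,} Topology Appl. \textbf{155} (2008), 1561--1575.

\bibitem{PP} Yu.I. Petunin and A.N. Plichko, \textit{Some properties of the set of functionals that attain a supremum on the unit sphere,} Ukrain. Mat. Zh. \textbf{26} (1974), 102--106.

\bibitem{randri} N.L. Randrianarivony, \textit{Characterization of quasi-Banach spaces which coarsely embed into a Hilbert space,} Proc. Amer. Math. Soc. \textbf{134} (2006), 1315--1317.

\bibitem{rosendal} C. Rosendal, \textit{Equivariant geometry of Banach spaces and topological groups,} Forum Math. Sigma \textbf{5} (2017), e22.

\bibitem{sari} B. Sari, \textit{A coarse-Lipschitz embedding of $c_0$ into a separable dual Banach space,} arXiv:2608.04117.

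\bibitem{solecki} S. Solecki, \textit{Extending partial isometries,} Israel J. Math. \textbf{150} (2005), 315--332.

\bibitem{vershik} A.M. Vershik, \textit{Globalization of the partial isometries of metric spaces and local approximation of the group of isometries of Urysohn space,} Topology Appl. \textbf{155} (2008), 1618--1626.

\bibitem{weaver} N. Weaver, \textit{Lipschitz Algebras,} 2nd ed., World Scientific, 2018.

\end{thebibliography}
\end{document}
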